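\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HR}{\mathsf{Homeo}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\I}{\mathcal{I}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{cor}[thmA]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Actions of K\"ahler Groups on the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the minimal actions on the line, by homeomorphisms, of the fundamental group of a compact K\"ahler manifold. Such an action is either by translations or, up to a central cyclic subgroup, it factors through a holomorphic map to a hyperbolic orbifold curve. It follows that a K\"ahler group acts non-trivially on the line if and only if it surjects onto $\Z$. In particular, the fundamental group of a closed complex hyperbolic manifold with vanishing first Betti number is not left-orderable.
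\end{abstract}

\maketitle

\section{Introduction}

Higman's group is perfect and has no non-trivial finite quotient. Nevertheless, Rivas and Triestino \cite{RT} proved that it acts faithfully on the real line by orientation-preserving homeomorphisms, or equivalently that it is left-orderable. It thus joins the examples of Thurston \cite{Th} and Bergman \cite{Be} of finitely generated groups that act on the line without being \emph{indicable}, that is, without having a homomorphism onto $\Z$.

Few hypotheses are known to rule out this phenomenon. A finitely generated group with a non-trivial action is indicable if the action is by $C^1$-diffeomorphisms of a compact interval \cite{Th}, or if the group is amenable \cite{WM}. Irreducible lattices in semisimple Lie groups of higher rank and finite centre do not act at all, by a theorem of Deroin and Hurtado \cite{DH}, whose proof does not apply in rank one.

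Our goal is to settle the matter for \emph{K\"ahler groups}, the fundamental groups of compact K\"ahler manifolds, and to determine where their actions come from. This class contains the fundamental groups of all smooth complex projective varieties. Throughout, actions preserve the orientation, and an action is \emph{minimal} if all its orbits are dense. Surface groups have a great variety of minimal actions on the line. We show that they account for essentially all the others.

\begin{thmA}\label{t:main}
Let $M$ be a compact connected K\"ahler manifold, with universal cover $X$ and fundamental group $\Gamma$. For every minimal action $\varphi:\Gamma\to\HR_+(\R)$, one of the following holds.
\begin{enumerate}[(1)]
\item The action is conjugate to an action by translations.
\item There are a cocompact Fuchsian group $\Lambda$, a surjective homomorphism $\sigma:\Gamma\to\Lambda$, and a $\sigma$-equivariant holomorphic map from $X$ onto the unit disc $\D$, such that $\varphi(\ker\sigma)$ is either trivial, or generated by a homeomorphism without fixed points that commutes with $\varphi(\Gamma)$.
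\end{enumerate}
\end{thmA}

No regularity is assumed. Minimality is a harmless restriction, since an action of a finitely generated group without global fixed points either has a discrete orbit or is semi-conjugate to a minimal action. We deduce that K\"ahler groups obey the same law as amenable groups.

\begin{cor}\label{c:indicable}
A K\"ahler group has a non-trivial action on the line if and only if it surjects onto $\Z$. In particular, every non-trivial left-orderable K\"ahler group has positive first Betti number.
\end{cor}

\begin{cor}\label{c:lattices}
Let $\Gamma$ be a torsion-free cocompact lattice in $\mathsf{PU}(n,1)$ with finite abelianization. Then every action of $\Gamma$ on the line is trivial, and $\Gamma$ is not left-orderable.
\end{cor}

This applies to the fundamental groups of all fake projective planes \cite{PY}, and to the congruence lattices with vanishing first Betti number studied in \cite{Cl}. Corollary~\ref{c:indicable} also shows that K\"ahler groups with property (T) act trivially on the line. This answers \cite[Question~3]{Na} negatively within this class, and recovers the theorem of \cite{DH} for torsion-free cocompact lattices of Hermitian type.

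Theorem~\ref{t:main} belongs to a family of factorization theorems for K\"ahler groups. Gromov and Schoen \cite{GS} treated actions on trees, and Delzant and Gromov \cite{DG} treated groups with many cuts. On the line, the closest earlier results that we know concern actions through a Lie group: the affine case is governed by Delzant's work on solvable quotients \cite{De}, and the projective case by the classification of rank two local systems of Corlette and Simpson \cite{CS}. The usual method is to build an equivariant harmonic map to a non-positively curved space on which $\Gamma$ acts by isometries, and to apply the Bochner formula of Siu \cite{Si} and Sampson \cite{Sa}. An action by homeomorphisms of the line provides no such space.

Instead, in Section~\ref{s:u} we realize the line as an invariant, totally ordered family of harmonic functions $u(\cdot,t)$ on $X$. This is a Riemannian version of the harmonic actions of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, which also underlie \cite{DH}, and $\partial_tu\,dt$ is a harmonic measure in the sense of Garnett \cite{Ga}. This measure depends on the point of $X$, and so an error term appears in the Bochner formula. In Section~\ref{s:vanishing} we show that integration by parts \emph{along the line} turns the error into a multiple of the main term, so that the functions $u(\cdot,t)$ are pluriharmonic. A second identity, which involves pairs of points of the line, shows that their differences all depend on a single complex variable. In Section~\ref{s:disc} this variable is identified with a map to $\D$, whose monodromy we prove to be discrete. Corollary~\ref{c:indicable} is proved in Section~\ref{s:consequences}, together with a version of Theorem~\ref{t:main} for circle actions with vanishing Euler class.

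\begin{rem}
The cyclic group in (2) is needed. Let a surface group act minimally on $\R$ by homeomorphisms that commute with the integer translations and are not conjugate to translations. Let $\Z^2$ act by integer translations. The product is a K\"ahler group, and its action does not factor through a cocompact Fuchsian group.

Compactness is needed too. The group $\langle x,y,z\mid x^2=y^3=z^7=xyz\rangle$ is perfect and left-orderable \cite{Be}, and it is the fundamental group of the smooth quasi-projective surface $\{z_1^2+z_2^3+z_3^7=0\}\setminus\{0\}$ \cite{Mi}. Finally, the theorem fails for general circle actions. A torsion-free irreducible cocompact lattice in $\PSL_2(\R)\times\PSL_2(\R)$ is a K\"ahler group with finite abelianization, and it acts minimally on the circle through either factor.
\end{rem}

\section{The construction of $u$}\label{s:u}

\subsection{Preliminaries}

Let $M$, $X$, $\Gamma$ and $\varphi$ be as in Theorem~\ref{t:main}. In this section we only use the Riemannian metric, its volume form $\vol$ and its Laplacian $\Delta$. Fix a point $p_0\in X$ and a compact set $K\ni p_0$ with $\Gamma K=X$. Fix also a smooth compactly supported function $b\geq0$ on $X$ with $\sum_{\gamma\in\Gamma}b\circ\gamma=1$.

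We freely use the Harnack inequality and the interior estimates for solutions of $\Delta h=\varepsilon h$, which are uniform in $\varepsilon\in[0,1]$. Since $M$ is compact, $\Gamma$-invariant harmonic functions on $X$ are constant, and there is a constant $C_0$ such that
\begin{equation}\label{e:harnack}
|dh|\leq C_0\,h\qquad\text{for every positive harmonic function $h$ on $X$.}
\end{equation}
For functions of $(p,t)\in X\times\R$, the operators $d$, $\Delta$, $\partial$ and $\bar\partial$ always refer to the variable $p$.

\begin{prop}\label{p:u}
There are an action $\psi$ of $\Gamma$ on $\R$, a continuous non-decreasing surjection $\pi:\R\to\R$ with $\pi\circ\psi(\gamma)=\varphi(\gamma)\circ\pi$, and a continuous function $u:X\times\R\to\R$ with the following properties.
\begin{enumerate}[(i)]
\item $u(\gamma p,\psi(\gamma)(t))=u(p,t)$ for all $\gamma\in\Gamma$.\label{i:inv}
\item Each $u(\cdot,t)$ is harmonic, each $u(p,\cdot)$ is an increasing homeomorphism of $\R$, and $u(p_0,t)=t$.\label{i:harm}
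\item $|du|$ is bounded on $X\times\R$.\label{i:bdd}
\end{enumerate}
\end{prop}

\subsection{A line of harmonic functions}

\begin{lem}\label{l:line}
There are an open interval $J$, an action $\psi$ on $J$, an equivariant continuous non-decreasing surjection $\pi:J\to\R$, and a function $u:X\times J\to J$ satisfying \eqref{i:inv} and \eqref{i:harm} with $J$ in place of $\R$.
\end{lem}

\begin{proof}
In this proof $\gamma t$ stands for $\varphi(\gamma)(t)$. The function
\[w(p,t)=\sum_{\gamma\in\Gamma}b(\gamma^{-1}p)\,\gamma^{-1}t\]
is continuous, invariant under the diagonal action, and strictly increasing in $t$. Since $w(\gamma^{-1}p_0,t)=w(p_0,\gamma t)$, each $w(\cdot,t)$ is unbounded from above and from below.

Let $f(x)=x/(1+x)$ for $x\geq0$ and $f(x)=0$ for $x\leq 0$. For $k\geq1$, let $R_k=\int_0^\infty e^{-s/k}e^{s\Delta}ds$ be the resolvent $(1/k-\Delta)^{-1}$. It acts on bounded functions and has a positive $\Gamma$-invariant kernel. Set
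\[U_k^\pm(\cdot,t)=R_k\big[f(\pm w(\cdot,t)-k)\big].\]
These functions are positive and invariant. Moreover $U_k^+$ is strictly increasing in $t$, and $U_k^-$ is strictly decreasing. Define
\[v_k=c_k\left(\frac{U_k^+}{U_k^+(p_0,0)}-\frac{U_k^-}{U_k^-(p_0,0)}\right),\]
where $c_k>0$ is chosen so that $v_k(p_0,1)-v_k(p_0,-1)=1$. Then $v_k$ is invariant, increasing in $t$, and $v_k(p_0,0)=0$. It satisfies $\Delta v_k=v_k/k$ on the set $\{|w|<k\}$, and these sets exhaust $X\times\R$.

We check that the sequence $(v_k)$ is locally bounded. By minimality, an interval $[s,t]$ is covered by finitely many intervals $\gamma_j(-1,1)$. Hence
\begin{equation}\label{e:cover}
0\leq v_k(p,t)-v_k(p,s)\leq\sum_j\big(v_k(\gamma_j^{-1}p,1)-v_k(\gamma_j^{-1}p,-1)\big).
\end{equation}
By the Harnack inequality, the right-hand side is bounded as $k\to\infty$, locally uniformly in $p$. It remains to bound $g_k=v_k(\cdot,0)$. For each $\gamma$, the difference
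\[g_k(\gamma p)-g_k(p)=v_k(p,\gamma^{-1}0)-v_k(p,0)\]
is locally bounded by \eqref{e:cover}, so it is enough to bound $m_k=\sup_K|g_k|$. Suppose $m_k\to\infty$ along a subsequence. Then $g_k/m_k$ is locally bounded, and subconverges to a $\Gamma$-invariant harmonic function. This function vanishes at $p_0$ and has supremum norm $1$ on $K$, which is absurd.

Let $Q$ be the union of the orbits of the rational numbers. Along a subsequence, $v_k(\cdot,t)$ converges to a harmonic function $u_t$ for every $t\in Q$. The family $(u_t)_{t\in Q}$ is non-decreasing, and satisfies $u_{\gamma t}\circ\gamma=u_t$ and $u_1\neq u_{-1}$. It is in fact strictly increasing at every point. Otherwise the maximum principle gives $u_s=u_t$ for some $s<t$. The family is then constant on each interval $\gamma(s,t)$, and since these intervals cover $\R$, it is constant.

For $t\in\R$, let $u_t^-\leq u_t^+$ be the left and right limits of the family at $t$. Let $\mathcal L$ be the set of all functions $(1-c)u_t^-+cu_t^+$, with $t\in\R$ and $c\in[0,1]$. It consists of harmonic functions, it is $\Gamma$-invariant, and it is totally ordered by strict pointwise inequality. Evaluation at any point $p$ maps $\mathcal L$ bijectively onto the open interval $(\inf_tu_t(p),\sup_tu_t(p))$. If one of the endpoints is finite for some $p$, then by Harnack's theorem it defines an invariant harmonic function of $p$, hence a constant. So this interval $J$ does not depend on $p$.

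Identify $\mathcal L$ with $J$ by evaluation at $p_0$. This gives the action $\psi$ and the function $u$. The map $\pi$ sends $(1-c)u_t^-+cu_t^+$ to $t$. It is monotone and onto, hence continuous.
\end{proof}

From now on we write $\gamma t$ for $\psi(\gamma)(t)$.

\subsection{Integration}

For $s<t$, put
\[h_{s,t}=u(\cdot,t)-u(\cdot,s).\]
This is a positive harmonic function, with $h_{s,t}(p_0)=t-s$ and $h_{\gamma s,\gamma t}\circ\gamma=h_{s,t}$. In particular,
\begin{equation}\label{e:increment}
\gamma t-\gamma s=h_{s,t}(\gamma^{-1}p_0).
\end{equation}
By the Harnack inequality, $\Gamma$ acts on $J$ by bi-Lipschitz maps, and the quotients $h_{s,t}/(t-s)$ form a precompact family in $C^\infty_{\rm loc}(X)$. Thus $u$ and all its derivatives in $p$ are locally Lipschitz in $(p,t)$. For almost every $t$, the derivative
\[\rho(\cdot,t)=\partial_tu(\cdot,t)\]
exists on a countable dense subset of $X$, and hence in $C^\infty_{\rm loc}(X)$. It is a positive harmonic function. The measures $\rho(p,t)\,dt$ on $J$ form an equivariant family.

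We consider families $\alpha=(\alpha_t)_{t\in J}$ of differential forms on $X$, measurable in $t$ and locally bounded. Such a family is \emph{invariant} if $\gamma^*\alpha_{\gamma t}=\alpha_t$ for all $\gamma$ and almost all $t$. For instance, $du$ and $d\rho/\rho$ are invariant. It has \emph{bounded support} if it vanishes wherever $u$ lies outside some compact subset of $J$. For a family of top degree with bounded support, set
\[\I(\alpha)=\int_J\int_Xb\,\alpha_t\;dt.\]
The change of variable $x=u(p,t)$ gives
\begin{equation}\label{e:volume}
\I\big(f(u)\rho\,\vol\big)=\vol(M)\int_Jf(x)\,dx.
\end{equation}
If $\alpha$ is locally Lipschitz in $t$, then clearly
\begin{equation}\label{e:vertical}
\I(\partial_t\alpha)=0.
\end{equation}
We also have a Stokes formula in the direction of $X$.

\begin{lem}\label{l:stokes}
Let $\alpha$ be an invariant family of $C^1$ forms of degree $\dim_\R X-1$, with bounded support and with $d\alpha$ locally bounded. Then $\I(d(\rho\alpha))=0$.
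\end{lem}

\begin{proof}
By Stokes' theorem, $\I(d(\rho\alpha))=-\int_J\int_Xdb\wedge\rho\alpha\,dt$. Multiply the integrand by $1=\sum_\gamma b\circ\gamma$, and move the term indexed by $\gamma$ by the diagonal action of $\gamma$. Since $\rho\alpha\,dt$ is invariant, we obtain
\[-\int_J\int_Xb\sum_\gamma d(b\circ\gamma^{-1})\wedge\rho\alpha\,dt=0.\qedhere\]
\end{proof}

For $x\in J$, define a $1$-form $A_x$ on $X$ by $A_x(p)=du(p,t)$, where $t$ is the solution of $u(p,t)=x$. It is $\Gamma$-invariant, so it is a form on $M$. Applying \eqref{e:harnack} to the functions $h_{s,t}$ gives
\begin{equation}\label{e:lip}
|A_x-A_y|\leq C_0|x-y|.
\end{equation}
The next lemma is the continuous counterpart of the area argument in \cite{DKNP}.

\begin{lem}\label{l:energy}
The energy $E(x)=\int_M|A_x|^2\,\vol$ does not depend on $x$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(J)$. Since $u$ is harmonic and $d\rho=\partial_tdu$, we have
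\[d\big(\rho\,\chi(u)*\!du\big)=\big(\chi'(u)\rho|du|^2+\chi(u)\langle d\rho,du\rangle\big)\vol
=\tfrac12\Big(\chi'(u)\rho|du|^2+\partial_t\big(\chi(u)|du|^2\big)\Big)\vol.\]
Lemma~\ref{l:stokes} and \eqref{e:vertical} give $\int_J\chi'(x)E(x)\,dx=0$. By \eqref{e:lip} the function $E$ is continuous, so it is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:u}]
Suppose that $J$ has a finite endpoint $c$. Applying \eqref{e:harnack} to $|c-u(\cdot,t)|$ gives $|A_x|\leq C_0|c-x|$. By Lemma~\ref{l:energy} the energy vanishes, so that $u(p,t)=t$ for all $p$. Then $\psi$ is trivial by \eqref{i:inv}, a contradiction. Hence $J=\R$.

It remains to prove \eqref{i:bdd}. Let $B\supset K$ be a connected, relatively compact open set with smooth boundary. The function $g_t=u(\cdot,t)-t$ is harmonic and vanishes at $p_0$. By \eqref{e:lip} it satisfies
\[|dg_t|\leq|A_t|+C_0|g_t|,\]
and by Lemma~\ref{l:energy} the norms $\|A_t\|_{L^2(B)}$ are bounded.

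Suppose that $\|g_t\|_{L^2(B)}\to\infty$ along a sequence. Then the functions $g_t/\|g_t\|_{L^2(B)}$ are bounded in $W^{1,2}(B)$. By Rellich's theorem they subconverge, in $L^2(B)$ and in $C^\infty_{\rm loc}(B)$, to a harmonic function $g$ of norm $1$. It satisfies $g(p_0)=0$ and $|dg|\leq C_0|g|$. Gronwall's lemma along paths gives $g=0$, a contradiction. So the functions $g_t$ are bounded in $L^2(B)$. Hence $du$ is bounded on $K\times\R$, and by invariance on $X\times\R$.
\end{proof}

\section{Two vanishing results}\label{s:vanishing}

We now use the K\"ahler form $\omega$. Both propositions below are trivial when the complex dimension $n$ of $M$ is $1$, so we assume $n\geq2$. Put $\Psi=\omega^{n-2}$ and $d^c=i(\bar\partial-\partial)$. We recall three pointwise facts about real functions $f$ and $g$, in which $c$ denotes positive constants depending only on $n$.
\begin{enumerate}[(a)]
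\item For every $(1,1)$-form $\Theta$, the form $df\wedge d^cg\wedge\Theta\wedge\Psi$ is symmetric in $f$ and $g$.\label{i:sym}
\item If $f$ is harmonic, then $dd^cf\wedge dd^cf\wedge\Psi=-c\,|dd^cf|^2\,\vol$.\label{i:HR}
\item $df\wedge d^cf\wedge dg\wedge d^cg\wedge\Psi=c\,|\partial f\wedge\partial g|^2\,\vol$.\label{i:pos}
\end{enumerate}
The second one is the Hodge--Riemann relation for primitive $(1,1)$-forms.

Fix $\xi_0\in C_c^\infty(\R)$ equal to $1$ near $0$. For $L\geq1$, set $\xi(x)=\xi_0(x/L)$ and $\chi=\xi^2$, so that $\int_\R(\xi')^2=O(1/L)$. In the formulas below, $\xi$, $\chi$ and their derivatives are evaluated at $u(p,t)$. Constants denoted by $C$ do not depend on $L$.

\begin{prop}\label{p:plurih}
Every function $u(\cdot,t)$ is pluriharmonic.
\end{prop}

\begin{proof}
Put $P=dd^cu$ and $\beta=du\wedge d^cu$, and consider
\[I_1=\I(\rho\chi\,P\wedge P\wedge\Psi),\qquad I_2=\I(\rho\chi'\beta\wedge P\wedge\Psi),\qquad I_3=\I(\chi\,\partial_t\beta\wedge P\wedge\Psi).\]
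We have $\partial_t\beta=d\rho\wedge d^cu+du\wedge d^c\rho$. So by \eqref{i:sym},
\[d\rho\wedge d^cu\wedge P\wedge\Psi=\tfrac12\,\partial_t\beta\wedge P\wedge\Psi.\]
Lemma~\ref{l:stokes}, applied to $\chi\,d^cu\wedge P\wedge\Psi$, therefore gives
\begin{equation}\label{e:first}
I_1+I_2+\tfrac12I_3=0.
\end{equation}
Here $I_3$ is the error term caused by the variation of the measure. To compute it, apply \eqref{e:vertical} to $\chi\,\beta\wedge P\wedge\Psi$. Since $\partial_tP=dd^c\rho$, we get
\begin{equation}\label{e:second}
I_2+I_3+\I(dd^c\rho\wedge\alpha)=0,\qquad\text{where }\alpha=\chi\,\beta\wedge\Psi.
\end{equation}
The form $\alpha$ has type $(n-1,n-1)$, so that
\[\rho\,dd^c\alpha-dd^c\rho\wedge\alpha=d\big(\rho\,d^c\alpha-d^c\rho\wedge\alpha\big).\]
The family $d^c\alpha-\rho^{-1}d^c\rho\wedge\alpha$ is invariant, and Lemma~\ref{l:stokes} yields $\I(dd^c\rho\wedge\alpha)=\I(\rho\,dd^c\alpha)$. Now $d^cu\wedge\beta=0$, so $d^c\alpha=-\chi\,P\wedge d^cu\wedge\Psi$ and
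\[dd^c\alpha=-\chi'\beta\wedge P\wedge\Psi-\chi\,P\wedge P\wedge\Psi.\]
Thus the last term of \eqref{e:second} equals $-I_2-I_1$, and $I_3=I_1$. With \eqref{e:first}, we obtain
\[3I_1=-2I_2.\]
Let $Z=\I(\rho\,\xi^2|P|^2\vol)$, so that $I_1=-cZ$ by \eqref{i:HR}. The form $\beta$ is bounded by Proposition~\ref{p:u}.\ref{i:bdd}. By the Cauchy--Schwarz inequality and \eqref{e:volume},
\[Z\leq C\,\I\big(\rho\,|\xi\xi'|\,|P|\,\vol\big)\leq C\,Z^{1/2}\Big(\int_\R(\xi')^2\Big)^{1/2}.\]
Hence $Z=O(1/L)$. Letting $L\to\infty$, we see that $P$ vanishes almost everywhere on $\{b>0\}\times\R$. By continuity and invariance it vanishes everywhere.
\end{proof}

It follows that the functions $h_{s,t}$ and $\rho(\cdot,t)$ are pluriharmonic as well.

\begin{prop}\label{p:rank}
For all $s<t$ and $s'<t'$, we have $\partial h_{s,t}\wedge\partial h_{s',t'}=0$.
\end{prop}

\begin{proof}
The family $T=\rho^{-2}d\rho\wedge d^c\rho$ is invariant, and bounded by \eqref{e:harnack}. Since $\rho$ is pluriharmonic, the form $\rho T=dd^c(\rho\log\rho)$ is closed.

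Fix $R>0$ and put $\kappa(r)=\max(R-r,0)^2$. We introduce a second point $\tau>t$ of the line, and abbreviate $h=h_{t,\tau}$ and $\rho_\tau=\rho(\cdot,\tau)=\partial_\tau h$. The formula
\[\zeta_t=\int_t^\infty\kappa(h)\,d^ch\;\rho_\tau\,d\tau\]
defines an invariant family of $C^1$ forms. Since $dd^ch=0$,
\[d\zeta_t=\int_t^\infty\big(\kappa'(h)\rho_\tau\,dh\wedge d^ch+\kappa(h)\,d\rho_\tau\wedge d^ch\big)\,d\tau.\]
Define $q(p,t,\tau)$ by $T\wedge dh\wedge d^ch\wedge\Psi=q\,\vol$. By \eqref{i:pos} we have $q=c\,|\partial\log\rho\wedge\partial h|^2$. By \eqref{i:sym} we have
\[T\wedge d\rho_\tau\wedge d^ch\wedge\Psi=\tfrac12\,\partial_\tau q\;\vol.\]
The function $\kappa(h)q$ is Lipschitz in $\tau$, and it vanishes at $\tau=t$ and for large $\tau$. Integrating by parts in $\tau$, we obtain
\[T\wedge d\zeta\wedge\Psi=\Big(\int_t^\infty\big(\kappa'(h)\rho_\tau q+\tfrac12\kappa(h)\,\partial_\tau q\big)d\tau\Big)\vol
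=-\tfrac12\Big(\int_t^\infty|\kappa'(h)|\,q\,\rho_\tau\,d\tau\Big)\vol.\]
Apply Lemma~\ref{l:stokes} to $\chi\,T\wedge\zeta\wedge\Psi$. As $\rho T$ is closed, this gives
\[Z:=\I\Big(\rho\chi\int_t^\infty|\kappa'(h)|\,q\,\rho_\tau\,d\tau\;\vol\Big)=2\,\I\big(\rho\chi'\,T\wedge du\wedge\zeta\wedge\Psi\big).\]

At each point, $(df,dg)\mapsto T\wedge df\wedge d^cg\wedge\Psi/\vol$ is a positive semi-definite symmetric bilinear form. Since $T$ and $du$ are bounded, it follows that $|T\wedge du\wedge d^ch\wedge\Psi|\leq C\sqrt q$. We now use the Cauchy--Schwarz inequality, together with the change of variables $x=u$ and $r=h$:
\[Z\leq C\,\I\Big(\rho\,|\xi\xi'|\int_t^\infty\kappa(h)\sqrt q\,\rho_\tau\,d\tau\;\vol\Big)
\leq C\,Z^{1/2}\Big(\int_\R(\xi')^2\,dx\int_0^R\frac{\kappa^2}{|\kappa'|}\,dr\Big)^{1/2}.\]
The last integral is finite, so $Z=O(1/L)$. Letting $L\to\infty$ and then $R\to\infty$, and using invariance, we find that $q=0$ almost everywhere. By continuity in $(p,\tau)$, for almost every $t$ we have
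\[\partial\rho(\cdot,t)\wedge\partial h_{t,\tau}=0\qquad\text{for all }\tau>t.\]
Taking differences in $\tau$ and integrating in $t$ proves the proposition when $[s,t]$ and $[s',t']$ have disjoint interiors. The general case follows by subdividing the two intervals.
\end{proof}

\section{A map to the disc}\label{s:disc}

We identify $\PSL_2(\R)$ with the group of automorphisms of $\D$. Theorem~\ref{t:main} rests on the following statement.

\begin{prop}\label{p:disc}
Assume that some $h_{s,t}$ is not constant. Then there are a homomorphism $\sigma$ from $\Gamma$ onto a cocompact Fuchsian group, and a surjective $\sigma$-equivariant holomorphic map $F:X\to\D$, such that every $h_{s,t}$ is constant on the fibres of $F$.
\end{prop}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{t:main}]
If all the $h_{s,t}$ are constant, then $\psi$ acts by translations, by \eqref{e:increment}. Otherwise take $F$ and $\sigma$ from Proposition~\ref{p:disc}, and let $N=\ker\sigma$. For $\gamma\in N$ we have $F(\gamma^{-1}p_0)=F(p_0)$, so \eqref{e:increment} shows again that $\psi(\gamma)$ is a translation.

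Every $g\in\Gamma$ has bounded displacement, because $gt-t=u(g^{-1}p_0,t)-u(p_0,t)$ and $du$ is bounded. If $g$ conjugates the translation by $a$ to the translation by $a'$, then $g(ka)=g(0)+ka'$ for all $k\in\Z$, and so $a=a'$. Thus $\psi(N)$ is central in $\psi(\Gamma)$. If $\psi(N)$ is a dense group of translations, then $\psi(\Gamma)$ consists of translations. In the remaining case $\psi(N)$ is cyclic, possibly trivial.

We now return to $\varphi$. Suppose that $\psi$ acts by translations. They cannot form a cyclic group, since $\varphi$ is minimal. So they are dense, $\pi$ is injective, and (1) holds. Otherwise $\varphi(N)$ is generated by a central element of $\varphi(\Gamma)$. The fixed set of this element is closed and invariant, hence empty or all of $\R$, and (2) holds.
\end{proof}

\subsection{Building the map}

The construction in the next lemma goes back to Stein \cite{St}. We include it for completeness.

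\begin{lem}\label{l:stein}
Assume that some $h_{s,t}$ is not constant. Then there are a homomorphism $\sigma:\Gamma\to\PSL_2(\R)$, a non-constant $\sigma$-equivariant holomorphic map $F:X\to\D$, and harmonic functions $H_{s,t}$ on $\D$ such that $h_{s,t}=H_{s,t}\circ F$.
\end{lem}

\begin{proof}
Since $X$ is simply connected, each $h_{s,t}$ is the real part of a holomorphic function. Let $f$ be such a function which is not constant, and let $\mathcal A$ be the set of holomorphic functions $g$ on $X$ with $dg\wedge df=0$. By Proposition~\ref{p:rank}, every $h_{s,t}$ is the real part of an element of $\mathcal A$. In particular $f\circ\gamma\in\mathcal A$ for all $\gamma$, and hence $\mathcal A$ is $\Gamma$-invariant. Let $\Phi=(g)_{g\in\mathcal A}:X\to\C^{\mathcal A}$.

Call \emph{chart} a triple $(W,z,\nu)$ of the following kind: $W\subset X$ is open and connected, $z:W\to\C$ is holomorphic and non-constant, $\nu:z(W)\to\C^{\mathcal A}$ is injective with holomorphic coordinates, and $\Phi=\nu\circ z$ on $W$.

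We show that every $p\in X$ lies in a chart. Choose coordinates $(y,x)\in B\times B'$ centred at $p$, where $B\subset\C^{n-1}$ is a ball and $B'$ is a disc, such that $f(0,x)=f(p)+x^m$ for some $m\geq1$. Let $W$ be the part of $B\times B'$ where $|f-f(p)|<\delta$. If $B$ and $\delta$ are small, each fibre of $f$ in $W$ is finite and proper over $B$. So every component of a smooth fibre meets $\{y=0\}$, and $\Phi$ is constant on such a component. By Sard's theorem and continuity, every value of $\Phi$ on $W$ is taken on $W\cap\{y=0\}$.

The $m$-th roots of unity $\epsilon$ such that $\Phi(0,\epsilon x)=\Phi(0,x)$ identically form a group, of some order $e$. We can therefore write $\Phi(0,x)=\nu(x^e)$. For every other $m$-th root of unity, the equation $\Phi(0,\epsilon x)=\Phi(0,x)$ has $x=0$ as an isolated solution. Hence $\nu$ is injective if $\delta$ is small. So $\Phi=\nu\circ z$ on $W$ for a unique function $z$, and $z^{m/e}=f-f(p)$. This function is locally bounded and has closed graph, so it is continuous, and therefore holomorphic. Replacing $W$ by the component of $p$ gives a chart.

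Given two charts, the set $\{(a,a')\mid\nu(a)=\nu'(a')\}$ is an analytic subset of $z(W)\times z'(W')$, on which both projections are injective. Near each of its non-isolated points, it is therefore the graph of a biholomorphism. Glue together the open sets $z(W)$, over all charts, along these biholomorphisms. The non-isolated points form a closed set, so the result is Hausdorff. It is a Riemann surface $S$, and the functions $z$ define a surjective holomorphic map $X\to S$ through which every element of $\mathcal A$ factors. Since $\Gamma$ permutes the charts, it acts on $S$ by automorphisms, and this map is equivariant.

The function $\operatorname{Re}f$ descends to a non-constant positive harmonic function on $S$, so the universal cover of $S$ is $\D$. Let $F:X\to\D$ be a lift of $X\to S$. For each $\gamma$, there is an automorphism $\sigma(\gamma)$ of $\D$ with $F\circ\gamma=\sigma(\gamma)\circ F$. It is unique because $F$ is open, and so $\sigma$ is a homomorphism.
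\end{proof}

Let $\Omega$ be the pull-back by $F$ of the hyperbolic area form. It descends to a closed, semi-positive, non-zero $(1,1)$-form on $M$. Hence $\int_M\Omega\wedge\omega^{n-1}>0$, and
\begin{equation}\label{e:Omega}
[\Omega]\neq0\quad\text{in }H^2(M;\R).
\end{equation}

\subsection{Discreteness}

\begin{proof}[Proof of Proposition~\ref{p:disc}]
Take $F$, $\sigma$ and $H_{s,t}$ from Lemma~\ref{l:stein}, normalized so that $F(p_0)=0$. The open set $F(X)$ contains a hyperbolic $\varepsilon$-neighbourhood of the compact set $F(K)$. Since $F(X)=\sigma(\Gamma)F(K)$, it contains an $\varepsilon$-neighbourhood of itself. So $F$ is onto, and $\sigma(\Gamma)$ acts cocompactly on $\D$. It remains to prove that the closure $G$ of $\sigma(\Gamma)$ is discrete. Suppose that it is not.

\begin{claim}
We have $G=\PSL_2(\R)$.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise $G$ normalizes a proper non-zero Lie subalgebra. It then preserves a point of $\D$, a geodesic, or a point of $\partial\D$. The first two cases contradict cocompactness. In the last one, pass to the upper half-plane with the fixed point at infinity. The form $dx/y$ is a $G$-invariant primitive of the area form, which contradicts \eqref{e:Omega}.
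\end{proof}

Let $\widehat G$ be the group of pairs $(g,\hat g)\in G\times\HR_+(\R)$ such that
\begin{equation}\label{e:pairs}
H_{\hat g(s),\hat g(t)}\circ g=H_{s,t}\qquad\text{for all }s<t.
\end{equation}
It contains all the pairs $(\sigma(\gamma),\psi(\gamma))$. Since $H_{s,t}(0)=t-s$, every element of $\widehat G$ satisfies
\begin{equation}\label{e:increment2}
\hat g(t)-\hat g(s)=H_{s,t}(g^{-1}(0)).
\end{equation}

\begin{claim}
The projection $\widehat G\to G$ is onto.
\end{claim}

\begin{proof}[Proof of Claim]
Since $F$ is open and onto, every compact subset of $\D$ is contained in the image of a compact subset of $X$. As $du$ is bounded, it follows that $H_{s,t}(z)-(t-s)$ is bounded, uniformly in $s<t$, when $z$ stays in a compact set. By the Harnack inequality, $H_{s,t}(z)/(t-s)$ is also bounded away from $0$ and $\infty$. So by \eqref{e:increment2}, if $\sigma(\gamma)$ stays in a compact subset of $G$, then the maps $\psi(\gamma)$ are uniformly bi-Lipschitz and at uniformly bounded distance from translations.

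Let $g,g'\in G$, and choose $\gamma_k,\gamma_k'\in\Gamma$ with $\sigma(\gamma_k)\to g$ and $\sigma(\gamma_k')\to g'$. Translations commute, so the commutators $\psi([\gamma_k,\gamma_k'])$ stay at bounded distance from the identity. They are uniformly bi-Lipschitz, and hence subconverge to a homeomorphism. The relation \eqref{e:pairs} passes to the limit. So the image of $\widehat G$ contains every commutator $[g,g']$, and these generate $G$.
\end{proof}

If $g$ is a rotation around $0$, then $\hat g$ is a translation by \eqref{e:increment2}. So the elements of $\widehat G$ lying above rotations form a closed subgroup of $\mathsf{SO}(2)\times\R$, which projects onto $\mathsf{SO}(2)$. This subgroup contains a one-parameter subgroup projecting onto $\mathsf{SO}(2)$. In other words, there is $c\in\R$ such that
\[H_{s+c\theta,\,t+c\theta}(e^{i\theta}z)=H_{s,t}(z)\qquad\text{for all }\theta\in\R.\]
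If $c=0$, every $H_{s,t}$ is harmonic and radial, hence constant, against our assumption. So $c\neq0$.

The derivative $r_t=\partial_tH_{s,t}$ exists for almost every $t$, as a positive harmonic function on $\D$. By the last identity it exists for every $t$, and $r_{t+c\theta}(e^{i\theta}z)=r_t(z)$. In particular it is smooth in $(z,t)$. Put $\eta_t=\partial\log r_t$. For $(g,\hat g)\in\widehat G$, the map $\hat g$ is a diffeomorphism by \eqref{e:increment2}, and differentiating \eqref{e:pairs} in $t$ gives
\[g^*\eta_{\hat g(t)}=\eta_t.\]
The group $\widehat G$ acts transitively on $\D\times\R$, so the hyperbolic norm of $\eta_t(z)$ is a constant. This constant is not zero, since some $H_{s,t}$ is non-constant.

Finally, let $t(p)$ be the solution of $u(p,t(p))=0$. It is a continuous equivariant function of $p$. So $p\mapsto\eta_{t(p)}(F(p))$ defines a continuous, nowhere vanishing section of the complex line bundle $(F^*T^*\D)/\Gamma$ over $M$. But the curvature of this bundle is a non-zero multiple of $\Omega$. This contradicts \eqref{e:Omega}.
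\end{proof}

\section{Indicability, and actions on the circle}\label{s:consequences}

Recall that an action of a finitely generated group on the line without global fixed points has a minimal non-empty closed invariant set. Either this set is a discrete orbit, or it is perfect and unique. In the second case, collapsing its gaps yields a minimal action (see \cite{DNR}).

\begin{proof}[Proof of Corollary~\ref{c:indicable}]
A group that surjects onto $\Z$ acts by translations. Conversely, let $\Gamma$ act non-trivially. After restricting to a component of the complement of the fixed set, we may assume that there is no global fixed point. A discrete orbit gives a surjection onto $\Z$. Otherwise we obtain a minimal action $\varphi$, and apply Theorem~\ref{t:main}. In case (1) we have $H^1(\Gamma;\R)\neq0$, which is what we need. So assume (2), and put $N=\ker\sigma$.

If $\varphi(N)$ is trivial, then $\Lambda$ acts non-trivially on the line. Its elements of finite order act trivially, and the quotient of $\Lambda$ by the subgroup they generate is the fundamental group of the closed surface $\D/\Lambda$. So this surface has positive genus, and $\Gamma$ surjects onto $\Z$.

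If $\varphi(N)$ is infinite cyclic and central, it gives a non-zero element of $H^1(N;\R)^\Gamma$. Consider the exact sequence
\[H^1(\Gamma;\R)\to H^1(N;\R)^\Gamma\to H^2(\Lambda;\R)\to H^2(\Gamma;\R).\]
The space $H^2(\Lambda;\R)$ is spanned by the class of the area form, whose pull-back to $M$ is non-zero by \eqref{e:Omega}. So the last map is injective and the first one is onto. Hence $H^1(\Gamma;\R)\neq0$.
\end{proof}

Corollary~\ref{c:lattices} is a special case, since the quotient of the complex ball by such a lattice is a compact K\"ahler manifold. We end with the circle.

\begin{prop}\label{p:circle}
Let $\varphi$ be a minimal action of a K\"ahler group $\Gamma$ on the circle which lifts to an action on the line, that is, whose Euler class vanishes. Then either $\varphi$ is conjugate to an action by rotations, or there is $\sigma:\Gamma\to\Lambda$ as in Theorem~\ref{t:main} such that $\varphi(\ker\sigma)$ is a finite central subgroup of $\varphi(\Gamma)$.
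\end{prop}

\begin{proof}
We use the standard fact that a minimal action on the circle preserving a probability measure, for instance a minimal action of an abelian group, is conjugate to an action by rotations. Let $\tilde\varphi$ be a lift of $\varphi$. It has no global fixed point.

Suppose that $\tilde\varphi$ has a discrete orbit. The subgroup fixing this orbit pointwise is normal, with cyclic quotient. It has a fixed point on the circle, so by minimality it acts trivially there, and $\varphi(\Gamma)$ is cyclic.

Otherwise the minimal set of $\tilde\varphi$ is unique, and hence invariant under the deck transformations. It projects to a closed invariant subset of the circle, so it is all of $\R$, and Theorem~\ref{t:main} applies to $\tilde\varphi$. In case (1), the group $\varphi(\Gamma)$ is abelian. In case (2), the group $\varphi(\ker\sigma)$ is generated by a central element $g$. If $g$ has rational rotation number, then some power of $g$ has a fixed point, and this power is trivial by minimality. If not, $g$ has a unique invariant probability measure, which is then preserved by $\varphi(\Gamma)$.
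\end{proof}

\end{document}
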